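\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\s}{\mathfrak s}
\newcommand{\z}{\mathfrak z}\newcommand{\n}{\mathfrak n}\newcommand{\fa}{\mathfrak a}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\ad}{ad}
\newcommand{\der}{\mathrm{der}}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\smallskip\noindent{\it Proof:}\ }
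\newcommand{\fin}{\hfill$\square$\par}

\title{Polynomial Bounds in Some Cases\\ of the Mumford--Tate Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf ABSTRACT.} Vasiu proved the Mumford--Tate conjecture for abelian varieties of several Shimura types. We make his theorem quantitative for the $B_n$ and $D_n^{\R}$ types, for a large class of $A_n$ types, for the $D_n^{\mathbb H}$ types with $n$ prime, and for products of these. At each Hodge generic algebraic point of such a Shimura variety, the $p$-adic Galois image has an index in the Mumford--Tate group that is bounded, uniformly in $p$, by a polynomial in the degree and the Faltings height. For points of bounded degree we also get an adelic bound that is polynomial in the height. We use no Riemann hypothesis, no auxiliary prime, and no assumption on reduction or ramification.

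\medskip
\centerline{\bf Contents}
\begin{enumerate}\itemsep0pt
\item Introduction
\item An auxiliary abelian variety
\item Lie algebras that contain Hodge idempotents
\item Isogenies and Hodge--Tate operators
\item Hodge idempotents in characteristic $p$
\item The proof of the Main Theorem
\end{enumerate}

\section*{1. Introduction}

\hd{1.1. The conjecture.}
Let $A$ be an abelian variety over a number field $E\subset\C$. Put $L_A:=H_1(A(\C),\Z)$. Let $H_A$ be the Mumford--Tate group of $A_\C$, and let $X_A$ be the $H_A(\R)$-conjugacy class of its Hodge structure. The absolute Galois group of $E$ acts on the Tate modules through
$$\rho=(\rho_p)_p:\Gal(E)\to \mathbf{GL}(L_A\otimes\widehat\Z).$$
Let $H_A(\Z_p)$ be the stabilizer of $L_A\otimes\Z_p$ in $H_A(\Q_p)$. By theorems of Deligne [De2] and Bogomolov [Bo], the Mumford--Tate conjecture for $A$ amounts to the finiteness of the indices
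$$i_p(A):=[H_A(\Z_p):H_A(\Z_p)\cap\im(\rho_p)].$$
Our aim is to bound them.

\hd{1.2. Conventions and notations.}
Let $h(A)$ be the stable Faltings height, and let
$$\|A\|:=\max\{2,[E:\Q],h(A)\}.$$
Let $H_A^{\rm sc}$ be the simply connected cover of $H_A^{\der}$. Let $H_A^{\rm sc}(\Z_p)$ be the inverse image of $H_A(\Z_p)$ in $H_A^{\rm sc}(\Q_p)$, and let $H_A^{\rm sc}(\widehat\Z):=\prod_pH_A^{\rm sc}(\Z_p)$. The types of simple, adjoint Shimura pairs are as in [De1, 2.3.8] and [Va1, Def. 2.2.1].

We call $(L_A,H_A,X_A)$ the {\it triple} of $A$. Abelian varieties with isomorphic triples define Hodge generic points of one Shimura variety. The letter $c$ denotes positive integers that depend only on the isomorphism class of the triple, unless we say otherwise. Its value may change from one occurrence to the next.

\hd{1.3. Our results.}

\hd{1.3.1. Main Theorem.}
{\it Let $(L_0,H_0,X_0)$ be the triple of a complex abelian variety. Assume that each simple factor of the adjoint Shimura pair $(H_0^{\rm ad},X_0^{\rm ad})$ is of one of these types:

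\smallskip
{\bf (a)} $A_n$ type with a real factor $\mathbf{SU}(a,n+1-a)^{\rm ad}_\R$ such that $\gcd(a,n+1)=1$, or $A_3$ type;

{\bf (b)} $B_n$ type;

{\bf (c)} $D_n^{\R}$ type, $n\ge4$;

{\bf (d)} $D_n^{\mathbb H}$ type, $n\ge 5$ a prime.

\smallskip\noindent
Then there exists $c$ such that the following hold for every number field $E\subset\C$ and every abelian variety $A$ over $E$ whose triple is isomorphic to $(L_0,H_0,X_0)$.

\smallskip
{\bf (i)} For every prime $p$ we have $i_p(A)\le\|A\|^c$.

{\bf (ii)} For every prime $p>\|A\|^c$, the group $\im(\rho_p)$ contains the image of $H_A^{\rm sc}(\Z_p)$.

{\bf (iii)} The inverse image of $\im(\rho)$ in $H_A^{\rm sc}(\widehat\Z)$ has index at most $2^{c[E:\Q]}\|A\|^c$.}

\hd{1.3.2. Examples.}
All principally polarized abelian surfaces with $\End(A_\C)=\Z$ have the same triple, of $B_2$ type, so for them $c$ is an absolute constant. The Theorem also applies to the Kuga--Satake varieties at the Hodge generic points of any orthogonal Shimura variety, and to the Hodge generic points of any Shimura curve or ball quotient of Hodge type. The Shimura variety may be compact. Each class of $A_n$ types listed in [Va1, Ex. 1.3.5] satisfies (a).

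\hd{1.4. Earlier results.}
For the types (a) to (d), the finiteness of $i_p(A)$ is due to Vasiu [Va1, Thm. 1.3.4], who built on work of Pink [Pi] and others. Commelin [Co] showed that the conjecture passes to products. When the conjecture holds for $A$, Cadoret and Moonen [CM] proved that $i_p(A)$ is bounded independently of $p$ and obtained an adelic version; see also [HL]. These results do not control the dependence on $A$.

Polynomial bounds begin with Masser and W\"ustholz [MW1], who proved (ii) for elliptic curves. Lombardo [Lo1] bounded the adelic index for elliptic curves, and Chen [Ch] has treated varieties of $\mathbf{GL}_2$ type with real multiplication. Lombardo [Lo2] also obtained explicit forms of (ii) for abelian surfaces, under ramification hypotheses at $p$. For general abelian varieties, Zywina [Zy] bounded the index of the image in the $p$-adic monodromy group for all $p$ above a threshold. That threshold involves the norm of an auxiliary prime with generic Frobenius, which he estimates under the generalized Riemann hypothesis.

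\hd{1.4.1. What is new and what is not covered.}
Theorem 1.3.1 replaces finiteness by an unconditional polynomial bound, at all primes, in the whole orthogonal case of [Va1] and in the cases (a) and (d). No condition is imposed on $\End(A)$, on the center of $H_A$, or on the number of simple factors.

The Theorem does not prove the conjecture for any new Shimura type. It also leaves out some types of [Va1, Thm. 1.3.4], notably $C_n$ with $n\ge3$ odd; Remark 6.6 gives the reason. We do not compute $c$.

\hd{1.5. On the proof.}
In Section 2 we enlarge $A$ without changing its adjoint group. This is a version of the shifting process of [Va1], based on [De1, 2.3.10]. The idea of arranging the center so that endomorphisms separate the simple factors comes from [Va1, Sect. 7]. We use all admissible central characters at once, which makes Frobenius tori unnecessary.

In Section 3 we show that a Lie subalgebra with the expected associative envelope and with enough Hodge cocharacters is large. The Nullstellensatz turns this into a statement over the integers. In Section 4 the associative envelope is controlled by isogeny estimates, as in [MW2], and the Hodge--Tate operators by the method of [Ta]. In Section 5 we construct Hodge cocharacters modulo $p$. For unramified primes of good reduction, arguments of this kind are due to Serre [Se3] and Wintenberger [Wi]; Breuil--Kisin modules allow us to drop both restrictions. Section 6 combines these results.

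\section*{2. An auxiliary abelian variety}

In Subsection 2.1 we construct a Shimura pair $(H,X)$ of Hodge type. In Subsections 2.2 and 2.3 we reduce the Main Theorem to it. Let $V_0:=L_0\otimes\Q$ and $G:=H_0^{\rm sc}$. Since $X_0$ has finitely many connected components, we may fix one, $X_0^+$, and consider only those $A$ whose Hodge structures lie in it.

\hd{2.1. A construction.}
Let $k\subset\C$ be a Galois CM field that contains the reflex field of $(H_0,X_0)$. Let $\Omega:=\Gal(k/\Q)$, and let $\iota\in\Omega$ be the complex conjugation. For $x\in X_0^+$, let $\tilde\mu_x$ be the fractional cocharacter of $G_\C$ that lifts the Hodge cocharacter of the adjoint group. Its conjugacy class $\tilde\mu$ does not depend on $x$. The classes $\gamma\tilde\mu$ are defined for $\gamma\in\Omega$, and $\iota\gamma\tilde\mu$ is the class inverse to $\gamma\tilde\mu$.

Let $\cN$ be the set of simple $G_{\Qb}$-modules obtained by taking, for each simple factor of $G_{\Qb}$:
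\begin{itemize}\itemsep0pt
\item the standard module and its dual in case (a);
\item the spin module in case (b);
\item the two half spin modules in case (c);
\item the standard module in case (d).
\end{itemize}
This set is Galois stable. Each $\gamma\tilde\mu$ acts on each $W\in\cN$ either trivially or with exactly two weights, which differ by $1$; see [De1, 1.3.9 and 2.3.8].

Let $\cP$ be the set of pairs $(W,f)$, with $W\in\cN$ and $f:\Omega\to\Q$, such that for all $\gamma\in\Omega$ we have
$$f(\gamma)+f(\iota\gamma)=1,\qquad f(\gamma)+w\in\{0,1\}\ \text{ for each weight $w$ of $\gamma\tilde\mu$ on $W$}.\eqno(1)$$
If $\gamma\tilde\mu$ has weights $w$ and $w-1$, then the second condition forces $f(\gamma)=1-w$ and $f(\iota\gamma)=w$. If it acts trivially, then $(f(\gamma),f(\iota\gamma))$ can be $(0,1)$ or $(1,0)$. Hence $\cP$ is finite and every $W\in\cN$ occurs in it. It is Galois stable for the action $(\sigma f)(\gamma):=f(\sigma^{-1}\gamma)$.

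Let $T$ be the torus over $\Q$ whose character group is generated by the functions $f$ that occur in $\cP$. Let $\nu$ be its fractional cocharacter $f\mapsto f(1)$. The representation $\bigoplus_{\cP}W\otimes f$ of $(G\times T)_{\Qb}$ is isomorphic to its Galois conjugates. So a multiple of it descends to a representation $V'$ over $\Q$.

By (1), $(\tilde\mu_x,\nu)$ acts on $V'_\C$ with weights $0$ and $1$, and its product with its complex conjugate acts by homotheties of weight $1$. It therefore defines a Hodge structure $x'$ of type $\{(-1,0),(0,-1)\}$ on $V'$. As each $f+\iota f$ is constant, $T_\R$ is compact modulo the homotheties. Thus $x'$ is polarizable, cf. [De1, 1.1.18 and 2.3.2].

Let $V:=V_0\oplus V'$. All the Hodge structures $(x,x')$ factor through the reductive group generated by the diagonal image of $G$, the connected center of $H_0$, and the image of $T$. They all have the same image in its abelianization. If $x$ has Mumford--Tate group $H_0$, then the Mumford--Tate group of $(x,x')$ surjects onto $H_0^{\rm ad}$, and so it contains the image of $G$. It is therefore one and the same group $H$ for all such $x$.

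Let $X$ be the $H(\R)$-conjugacy class that contains the $(x,x')$. Then $(H,X)$ is of Hodge type, its reflex field lies in $k$, we have $H^{\rm sc}=G$, and $H$ surjects onto $H_0$. By construction:

\smallskip
{\bf (*)} {\it For each $(W,f)\in\cP$, the $H_{\Qb}$-module $V_{\Qb}$ has a simple submodule $W(f)$ that is isomorphic to $W$ over $G_{\Qb}$. The center of $\Lie(H)$ acts on it through a linear form that depends only on $f$.}

\smallskip
We fix polarizations of $V_0$ and $V'$, and self dual lattices $L_1\subset V_0$ and $L'\subset V'$. Let $L:=L_1\oplus L'$.

\hd{2.2. Proposition.}
{\it Let $A$ be as in Theorem 1.3.1, with Hodge structure $x\in X_0^+$. The complex abelian variety defined by $L$ and $(x,x')$ has a model $B$ over a field $E_1\supset kE$ with the following properties: $[E_1:E]\le c$, $\|B\|\le c\|A\|$, $B[3]$ is rational over $E_1$, and $\Gal(E_1)$ acts on $L\otimes\widehat\Z$ through $H(\widehat\Z)$. The induced action on $V_0\otimes\mathbb A_f$ is the one attached to $A$.}

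\pf Let $\mathcal K\subset H(\widehat\Z)$ be the congruence subgroup of level $3$. Let $S$ be the canonical model over $k$ of the Shimura variety of $(H,X)$ of level $\mathcal K$. It carries an abelian scheme whose Tate module is associated to a $\mathcal K$-torsor over $S$. The lattices $L$ and $L_1$ define morphisms $\phi$ and $\phi_1$ from $S$ to Siegel modular varieties of level $3$. The fibers of $\phi_1$ are finite, because $X_0^+$ injects into the Siegel domain of $V_0$.

Let $y\in S(\C)$ be the point $[(x,x'),1]$. The abelian variety $A_1$ attached to $\phi_1(y)$ is related to $A_\C$ by an isogeny of fixed degree. This isogeny, the polarization of $A_1$, and its level structure are defined over $E(A[c])$. Hence $y$ is rational over an extension $E_1$ of $kE$ with $[E_1:E]\le c$, which we take to contain $E(A[c])$. Let $B$ be the fiber at $y$.

It remains to bound $h(B)$. On a Siegel modular variety, the Faltings height and a Weil height bound each other linearly, cf. [Fa, Sect. 3]. The Weil height of $\phi(y)$ is bounded linearly in terms of that of $\phi_1(y)$. Indeed, on a dense open subset of any irreducible subvariety of $S$ the coordinates of $\phi$ are algebraic functions of those of $\phi_1$, and one concludes by noetherian induction. Finally, $h(A_1)\le h(A)+c$.\fin

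\hd{2.3. A reduction.}
The image of $H(\Z_p)$ in $H_0(\Q_p)$ is commensurable with $H_0(\Z_p)$, with indices bounded independently of $p$. The two groups $G(\Z_p)$ defined by $L$ and by $L_0$ are commensurable for all $p$ and equal for almost all $p$. So it suffices to prove (i) to (iii) for $B$.

From now on we write $E$ for $E_1$, we put $d:=[E:\Q]$, and $\rho$ is the representation attached to $B$.

\section*{3. Lie algebras that contain Hodge idempotents}

Proposition 3.2 is the only further place where the list of types is used. Corollary 3.3 is its integral form.

\hd{3.1. Notations.}
Let $\h$, $\g$, and $\z$ be the intersections of $\End(L)$ with the Lie algebras of $H$, of $H^{\der}$, and of the center of $H$. Let $r:=\dim(H)$. Let $\cB=\End(B)$ be the commutant of $H$ in $\End(L)$, and let $\cD$ be the commutant of $\cB$ in $\End(L)$. The algebra $\cD_\Q$ is semisimple and is generated by $\h$.

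For $b\in\cB$ let $t(b):=\tr(b\,|\Lie(B))$. If $\mu$ is the Hodge cocharacter of a point of $X$, then $t(b)=\tr(b\,d\mu)$. So $t(b)$ lies in $O_k$ and does not depend on $B$.

Let $R$ be an $O_k$-algebra and let $\gamma\in\Omega$. A {\it Hodge idempotent of type $\gamma$} over $R$ is an element $\Theta\in\h\otimes R$ such that
$$\Theta^2=\Theta,\qquad \tr(b\Theta)=\gamma(t(b))\quad\text{for all }b\in\cB.$$

We will use the following classification ([Se1, Sect. 3], [Pi, Table 4.2]). Let $\s\subset\mathfrak{sl}(W)$ be a simple, irreducible Lie algebra over $\Qb$. Suppose that it contains a semisimple element with exactly two eigenvalues on $W$. Then one of the following holds:
\begin{itemize}\itemsep0pt
\item $\s=\mathfrak{sl}(W)$;
\item $(\s,W)\cong(\mathfrak{sl}_{m+1},\bigwedge^j)$ with $2\le j\le m-1$, and the multiplicities are $\binom m{j-1}$ and $\binom mj$;
\item $\s$ is $\mathfrak{sp}(W)$ or $\mathfrak{so}(W)$, or $W$ is a spin or half spin module; in these cases the multiplicities are equal.
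\end{itemize}

\hd{3.2. Proposition.}
{\it Let $\fa$ be a Lie subalgebra of $\h_{\Qb}$ that generates the associative algebra $\cD_{\Qb}$ and contains a Hodge idempotent $\Theta_\gamma$ of each type $\gamma\in\Omega$. Then $\g_{\Qb}\subset\fa$.}

\pf The simple $H$-submodules of $V_{\Qb}$ are simple over $\fa$, and non-isomorphic ones stay non-isomorphic. So $\fa$ is reductive. Its center commutes with $\cD$, and hence lies in $\z_{\Qb}$. Let $\fa':=[\fa,\fa]$. From (*) we get:

\smallskip
{\bf (**)} {\it If $W_1,W_2\in\cN$ are distinct and each $\gamma\tilde\mu$ has the same weights on both, then $W_1$ and $W_2$ are not isomorphic over $\fa'$.}
\smallskip

\noindent Indeed, for such $W_1$ and $W_2$ one function $f$ satisfies (1) for both. An isomorphism over $\fa'$ would then give $W_1(f)\cong W_2(f)$ over $\fa$.

Let $\theta_\gamma\in\fa'$ be the component of $\Theta_\gamma$ in $\g_{\Qb}$. We apply the trace condition to the central idempotents of $\cB_{\Qb}$. It shows that $\Theta_\gamma$ and $d(\gamma\mu)$ have the same rank on each simple submodule. Taking traceless parts, we see that $\theta_\gamma$ is semisimple on each $W\in\cN$, and that its eigenvalues are the weights of $\gamma\tilde\mu$, with the same multiplicities.

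\smallskip
{\bf Part I. One simple factor.} Let $\s$ be the image of $\fa'$ in a simple factor $\g_1$ of $\g_{\Qb}$. We show that $\s=\g_1$. Let $W\in\cN$ belong to $\g_1$. The Galois group permutes transitively the geometric simple factors of a $\Q$-simple group. So we can choose $\gamma$ such that the image $\theta$ of $\theta_\gamma$ in $\s$ is non-zero. In the first case of (a) we can moreover assume that its two multiplicities on $W$ are relatively prime.

The module $W$ is a tensor product of simple modules over the simple factors of $\s$. Since $\theta$ has only two eigenvalues, it acts non-trivially on only one tensor factor.

Suppose that the multiplicities are relatively prime. Then there is only one tensor factor, so $\s$ is simple. If the multiplicities are equal, then $\dim(W)=2$ and $\s=\g_1$. For $2\le j\le m-1$ we have $j\binom mj=(m-j+1)\binom m{j-1}$ and $\binom m{j-1}\ge m>j$, so these two binomial coefficients are not relatively prime. Thus $\s=\mathfrak{sl}(W)=\g_1$.

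Consider case (d), where $W$ is orthogonal and both multiplicities equal the prime $n\ge5$. If $\s$ were not simple, $W$ would be a tensor product of two self dual simple modules of dimensions $2$ and $n$. The first would be symplectic and the second orthogonal, so $W$ would be symplectic. Hence $\s$ is simple. The number $2n$ is not a power of $2$. Also $\binom{2j-1}j\ne n$: for $j=2$ this number is $3$, and for $j\ge3$ it exceeds all its prime divisors. As $\s\subset\mathfrak{so}(W)$, the classification gives $\s=\g_1$.

In the remaining cases, which include $A_3$ with signatures $(2,2)$, we have $\g_1=\mathfrak{so}(U)$ with $\dim(U)\ge5$. The eigenvalues of $\theta$ on the full spin module are $\pm\frac12$. Hence $\theta=e_+\wedge e_-$ for a hyperbolic pair $e_\pm$. It has the eigenvalues $\pm1$ on $e_\pm$ and vanishes on $U_0:=\langle e_+,e_-\rangle^\perp$. Decompose $U$ into simple $\s$-modules. Since $\theta$ is traceless on each of them, one summand $U_1$ contains both $e_+$ and $e_-$. This summand is non-degenerate.

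Suppose that $U_1\ne U$. Let $\varepsilon\in\mathbf O(U)$ be $-1$ on $U_1$ and $1$ on $U_1^\perp$; it centralizes $\s$. If $\varepsilon$ or $-\varepsilon$ has determinant $1$, then a lift of it to the spin group is a non-scalar $\s$-endomorphism of $W$, against Schur's lemma. Otherwise $\dim(U)$ is even and $\varepsilon$ interchanges the two half spin modules. They are then isomorphic over $\s$, against (**). So $U$ is simple over $\s$.

We finish as in [Za]. Let $\s=\s_{-1}\oplus\s_0\oplus\s_1$ be the grading defined by $\theta$, so that $\s_{\pm1}\subset e_\pm\wedge U_0$. The line spanned by $e_-$ is stable under $\s_{-1}\oplus\s_0$ and generates $U$. By the Poincar\'e--Birkhoff--Witt theorem we get $U_0=\s_1e_-$. Thus $\s_1=e_+\wedge U_0$, and likewise $\s_{-1}=e_-\wedge U_0$. These two spaces generate $\mathfrak{so}(U)$.

\smallskip
{\bf Part II. Two simple factors.} Suppose that $\fa'\ne\g_{\Qb}$. By Part I, some simple factor of $\fa'$ maps isomorphically onto two distinct simple factors $\g_1$ and $\g_2$. We claim that the resulting isomorphism $\g_1\cong\g_2$ carries some $W_1\in\cN$ to some $W_2\in\cN$.

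This is clear for the Lie types $A_n$ and $B_n$. For $D_4$, the set $\cN$ contains two of the three simple modules of dimension $8$ of each factor, which suffices. For $D_n$ with $n\ge5$ it is clear unless one factor falls under (c) and the other under (d). But then some $\theta_\gamma$ has three eigenvalues on the standard module of the first factor. It would have three on the standard module of the second factor as well, which is impossible.

Each $\theta_\gamma$ has the same eigenvalues on $W_1$ and $W_2$, and so does each $\gamma\tilde\mu$. This contradicts (**).\fin

\medskip
Let $\mathcal Y$ be the affine scheme over $O_k$ of tuples $(X_1,\dots,X_r,(\Theta_\gamma)_{\gamma\in\Omega})$, with $X_i\in\h$ and with $\Theta_\gamma$ a Hodge idempotent of type $\gamma$. A {\it bracket of length $a\ge1$} is an expression $\ad(Y_1)\cdots\ad(Y_a)X_i$, where each $Y_j$ is a member of the tuple. Brackets take values in $\g$.

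\hd{3.3. Corollary.}
{\it {\bf (a)} Let $F$ be a field over $O_k$ of characteristic $p>c$. If at a point of $\mathcal Y(F)$ the $X_i$ generate the algebra $\cD\otimes F$, then the brackets span $\g\otimes F$.

\smallskip
{\bf (b)} Let $p$ be any prime, let $k\hookrightarrow\C_p$ be an embedding, and let $\alpha\ge1$ be an integer. Consider a point of $\mathcal Y(\C_p)$ with $X_i\in\h\otimes\Z_p$ and $p^\alpha\Theta_\gamma\in\h\otimes O_{\C_p}$. Assume that the $\Z_p$-algebra generated by the $X_i$ contains $p^\alpha\cD$. Then the $O_{\C_p}$-span of the brackets of length at most $c$ contains $p^{c\alpha}\g$.}

\pf Fix bases of $\cD$ and $\g$. Let $I$ be the ideal generated by the determinants of all families of $\operatorname{rk}(\cD)$ monomials in the $X_i$. Let $J$ be the ideal generated by the determinants of all families of $\operatorname{rk}(\g)$ brackets.

Take a point of $\mathcal Y(\Qb)$ at which $I$ does not vanish. By Proposition 3.2, the Lie algebra generated by the tuple contains $\g_{\Qb}$. So the brackets span an ideal of $\g_{\Qb}$. If this ideal missed a simple factor, then the $X_i$ would commute on a module $W(f)$ of that factor. This cannot be, as they act irreducibly on it. Hence $J$ does not vanish at the point.

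The ideal $I$ is generated by finitely many of its determinants $a_i$, already in the polynomial ring over $\Z$ in the coordinates of the $X_i$. Likewise $J$ is generated by finitely many of its determinants $b_j$. The Nullstellensatz gives positive integers $D,N$ and functions $u_{ij}$ on $\mathcal Y$ such that
$$Da_i^N=\sum_ju_{ij}b_j.$$
This proves (a) for $p\nmid D$. In (b), some $a_i$ has valuation at most $\alpha\operatorname{rk}(\cD)$, and all $u_{ij}$ have valuation at least $-c\alpha$. So some $b_j$ has valuation at most $c\alpha$. The entries of this determinant have valuation at least $-c\alpha$, and Cramer's rule gives the result.\fin

\section*{4. Isogenies and Hodge--Tate operators}

Lemma 4.1 controls the algebra spanned by the Galois image. Lemma 4.2 controls the denominators of Hodge--Tate operators.

\hd{4.1. Lemma.}
{\it For each finite extension $E'$ of $E$ there exists a positive integer $m(E')\le([E':E]\,\|B\|)^c$ such that, for every prime $p$, the $\Z_p$-span of $\rho_p(\Gal(E'))$ contains $m(E')\cD$.}

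\pf We use the isogeny theorem of Masser and W\"ustholz in the form of [GR, Thm. 1.4]. It says that if $C$ and $C'$ are isogenous abelian varieties over $E'$, then there is an isogeny $C\to C'$ over $E'$ of degree at most $\kappa(C)$. Here $\kappa(C)$ is a power of $\max\{2,[E':\Q],h(C)\}$ whose exponent depends only on $\dim(C)$.

Let $C:=B_{E'}^{\operatorname{rk}(L)}$. Its Tate module is $\End(L)\otimes\widehat\Z$, with Galois acting by left multiplication. Let $R$ be the $\widehat\Z$-span of $\rho(\Gal(E'))$. For $j\ge1$, the module $R_j:=R+j!\End(L)\otimes\widehat\Z$ is the Tate module of an abelian variety isogenous to $C$ over $E'$. So the image of some endomorphism of $C$ is a submodule of $R_j$ of index $m_j\le\kappa(C)$.

This image contains $m_j\cdot1$. It is stable under left multiplication by $\cD$, because $\cD$ commutes with $\End(C)$. Hence $m_j\cD\subset R_j$. Let $m(E')$ be a value taken by infinitely many $m_j$. Then $m(E')\cD\subset\bigcap_jR_j=R$.\fin

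\medskip
Let $v=v_p$ be the valuation of $\C_p$ with $v(p)=1$, and let $\chi$ be the cyclotomic character. The {\it Hodge--Tate operator} of a Hodge--Tate representation is the $\C_p$-linear operator that acts as $j$ on the part isomorphic to a power of $\C_p(j)$.

The next Lemma is a quantitative form of results of [Ta]. Related integral bounds are proved in [BSSW]. We give a proof because we need the dependence on the field.

\hd{4.2. Lemma.}
{\it Let $K$ be an extension of $\Q_p$ of finite degree $m$, and put $\alpha:=1+v(m)$. Let $\Lambda$ be a Galois stable lattice in a Hodge--Tate representation of $\Gal(K)$ with weights in $\{-1,0,1\}$ and with operator $\Theta$. Then $p^{c\alpha}\Theta$ preserves $\Lambda\otimes O_{\C_p}$, where $c$ depends only on the rank of $\Lambda$.}

\pf We use Ax's theorem [Ax]: if $K'$ is algebraic over $\Q_p$, if $y\in\C_p$, and if $v(\sigma y-y)\ge\beta$ for all $\sigma\in\Gal(K')$, then $v(y-y')\ge\beta-2$ for some $y'\in K'$. We first prove that for $j\in\{\pm1,\pm2\}$ and $y\in\C_p$,
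$$v(\chi(\sigma)^j\sigma y-y)\ge0\ \text{ for all }\sigma\in\Gal(K)\quad\Longrightarrow\quad v(y)\ge-7-v(m).\eqno(2)$$

Put $\beta:=\lfloor-v(y)\rfloor-2$. We may assume that $\beta\ge2$. Let $z$ be the product of the translates of $y$ under a set of representatives of $\Gal(\Q_p)/\Gal(K)$. Then
$$\sigma z/z\equiv\chi(\sigma)^{-jm}\pmod{p^{\beta+2}}\quad\text{for all }\sigma\in\Gal(\Q_p).$$
We scale $z$ by a power of $p$ and apply Ax's theorem over $\Q_p(\mu_{p^\infty})$. We get $z'\in\Z_p[\mu_{p^\infty}]$ with $v(z')<1$ and $\sigma z'\equiv\chi(\sigma)^{-jm}z'\pmod{p^\beta}$.

Take $\sigma$ with $\chi(\sigma)=1+p^2$. We have $\Z_p[\mu_{p^\infty}]=\Z_p[\mu_{p^2}]\oplus\bigoplus_{i\ge3}Y_i$, where $Y_i$ is spanned by the primitive $p^i$-th roots of unity. If $\zeta$ is such a root, then $Y_i=\bigoplus_{0<a<p}\zeta^a\Z_p[\mu_{p^{i-1}}]$. The element $\sigma^{p^{i-3}}$ acts on each of these summands as a primitive $p$-th root of unity. Therefore $\sigma-1$ divides $p$ in $\End(Y_i)$.

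Write $z'=z_0+z_1$ with $z_0\in\Z_p[\mu_{p^2}]$ and $z_1\in\bigoplus Y_i$. Since $(\sigma-1)z'\equiv0\pmod{p^2}$, we have $z_1\equiv0\pmod p$. So $v(z_0)<1$. On the other hand, $(1-\chi(\sigma)^{-jm})z_0\equiv0\pmod{p^\beta}$. Hence $\beta<3+v(jm)\le4+v(m)$, and (2) follows.

Call $e\in\Lambda\otimes\C_p$ an eigenvector of weight $j$ if $\sigma e=\chi(\sigma)^je$ for all $\sigma\in\Gal(K)$. Call $e$ integral if it lies in $\Lambda\otimes O_{\C_p}$. We construct by induction integral eigenvectors $e_1,\dots,e_s$, of weights $j_1,\dots,j_s$, such that
$$\textstyle\sum x_ie_i\text{ is integral}\quad\Longrightarrow\quad v(x_i)\ge-c\alpha\text{ for all }i.\eqno(3)$$
For $s=\operatorname{rk}(\Lambda)$ this proves the Lemma.

Let $s<\operatorname{rk}(\Lambda)$, and take an eigenvector $e$ of some weight $j$ outside the span of the $e_i$. Scale it by a power of $p$ so that its image in the quotient by that span lies in the image of $\Lambda\otimes O_{\C_p}$, but not in $p$ times this image. Choose $y_i\in\C_p$ such that $e':=e+\sum y_ie_i$ is integral. Then
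$$\textstyle\chi(\sigma)^{-j}\sigma e'-e'=\sum_i(\chi(\sigma)^{j_i-j}\sigma y_i-y_i)e_i$$
is integral, and (3) applies to its coefficients.

If $j_i\ne j$, then (2) gives $v(y_i)\ge-c\alpha$. If $j_i=j$, then Ax's theorem gives the same bound after we add a $K$-multiple of $e_i$ to $e$. So $e_{s+1}:=p^{c\alpha}e$ is integral. If $xe+\sum x_ie_i$ is integral, then $v(x)>-1$, and hence $p\sum(x_i-xy_i)e_i$ is integral. This gives (3) for $s+1$.\fin

\section*{5. Hodge idempotents in characteristic $p$}

In this Section we attach Hodge idempotents to $\bar L:=L/pL$, for primes that are large compared with $d$ but may ramify in $E$.

\hd{5.1. Preliminaries.}
Since $H$ is reductive and contains the homotheties, it is the stabilizer of a tensor $\tau_H$ in $\cT(L)$, where $\cT(L)$ is a finite direct sum of tensor powers of $\End(L)$; see [De2, Prop. 3.1]. For $p>c$, the annihilator of $\tau_H$ in the Lie algebra $\End(\bar L)$ is $\h/p\h$.

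We recall what we need from [Ki, 1.2.8, 1.3.15, 2.1.5, 2.1.12, and 2.1.15]. Let $K$ be a completion of $E$ above a prime $p>3$, with residue field $\kappa$ and ramification index $e$. As $B[3]$ is rational, $B$ is semistable over $K$. Let $K_\infty$ be obtained by adjoining a compatible system of $p$-power roots of a uniformizer, so that $\Gal(K_\infty)=\Gal(\kappa((u)))$.

There is a finite free $W(\kappa)[[u]]$-module $\mathfrak M$ with a Frobenius $\varphi$, whose associated \'etale $\varphi$-module is that of the dual of $L\otimes\Z_p$. It is functorial for $\cB$. The cokernel $\mathcal Q$ of $\varphi^*\mathfrak M\to\mathfrak M$ is a free $O_K$-module, and $\mathcal Q[1/p]$ is dual to $\Lie(B_K)$, compatibly with $\cB$.

\hd{5.2. Proposition.}
{\it Let $p>cd$, and assume that $\bar L$ is a semisimple $\Gal(E)$-module. Let $\n\subset\End(\bar L)$ be a Galois stable subspace. Let $F$ be an algebraic closure of $\overline\F_p((u))$, and fix a homomorphism $O_k\to\overline\F_p$. Then for each $\gamma\in\Omega$ there exists a Hodge idempotent $\Theta$ of type $\gamma$ over $F$ such that $[\Theta,\n]\subset\n\otimes F$.}

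\pf By [Se2, Thm. 1], a tensor product of semisimple representations $U_i$ of a group in characteristic $p$ is semisimple if $\sum(\dim(U_i)-1)<p$. So all the tensor spaces below, which have bounded degree, are semisimple.

Choose a Galois equivariant projector of $\End(\bar L)$ onto $\n$. Enlarging $\cT$, let $\tau\in\cT(\bar L)$ consist of $\tau_H$ and this projector. Let $\beta:\End(\bar L)\to\cT(\bar L)$ be the Lie algebra action $Y\mapsto Y\tau$. Choose a Galois equivariant map $\beta'$ in the opposite direction with $\beta\beta'\beta=\beta$. An element of $\ker(\beta)\otimes F$ lies in $\h\otimes F$ and normalizes $\n\otimes F$.

Choose $K$ and $\kappa\subset\overline\F_p$ such that the induced map $O_k\to\overline\F_p$ is the fixed one composed with $\gamma$. Let $N$ be the $\kappa[[u]]$-dual of $\mathfrak M/p\mathfrak M$. We have a $\varphi$-equivariant identification
$$N[1/u]=(\bar L\otimes\kappa((u))^{\rm sep})^{\Gal(K_\infty)},$$
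and hence $N\otimes F=\bar L\otimes F$. Let $N'$ be the lattice spanned by $\varphi(N)$. Since $\mathcal Q/p\mathcal Q$ is free over $\kappa[u]/(u^e)$, we can write
$$N=N_0\oplus N_1,\qquad N'=N_0\oplus u^{-e}N_1.$$
The subspace $N_1/uN_1$ of $N/uN$ is dual to $\mathcal Q\otimes\kappa$. It is stable under $\cB$, and the trace of $b$ on it is the image of $\gamma(t(b))$.

Give $N_i$ degree $i$. This grades every tensor space $M=\End(N)^{\otimes a}=\bigoplus_{|i|\le a}M_i$. The corresponding lattice built from $N'$ is $M'=\bigoplus u^{-ei}M_i$.

A non-zero Galois invariant element of $\End(\bar L)^{\otimes a}$ lies in $M[1/u]$ and is fixed by $\varphi$. If its order with respect to $M$ is $w\in\Z$, then its order with respect to $M'$ is $pw$. The two orders differ by at most $ae\le ad$. For $p-1>ad$ this forces $w=0$. The element then lies in $M\cap M'$, and so modulo $u$ it has only components of degree $\ge0$. We apply this to $\tau$ and to $\beta'$.

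Let $\Theta_0$ be the projector onto $N_1$ along $N_0$. It acts as $i$ on tensors of degree $i$. Hence, modulo $u$, the element $\beta(\Theta_0)=\Theta_0\tau$ has only components of degree $\ge1$. The same is then true of $\beta'\beta(\Theta_0)$, which therefore lies in $\operatorname{Hom}(N_0,N_1)$ modulo $u$. So
$$\Theta_1:=\Theta_0-\beta'\beta(\Theta_0)\in\End(N)$$
annihilates $\tau$, and modulo $u$ it is a projector onto $N_1/uN_1$.

As we are in characteristic $p$, the powers $\Theta_1^{p^j}$ also annihilate $\tau$. They converge to an idempotent $\Theta$ congruent to $\Theta_1$ modulo $u$. Thus $\Theta$ lies in $\h\otimes F$, normalizes $\n\otimes F$, and commutes with $\cB$. For $b\in\cB$, the element $\tr(b\Theta)\in\kappa[[u]]$ is a sum of eigenvalues of $b$. It is therefore algebraic over $\F_p$, and hence constant. So it equals its reduction modulo $u$, which is the image of $\gamma(t(b))$.\fin

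\section*{6. The proof of the Main Theorem}

Proposition 6.1 bounds the level of the image at an arbitrary prime. Subsections 6.2 to 6.4 deal with large primes. The proof ends in Subsection 6.5.

For $j\ge2$ let $U_j:=\exp(p^j\g\otimes\Z_p)$. It is the group of elements of $H^{\der}(\Z_p)$ congruent to $1$ modulo $p^j$, and its index is at most $p^{cj}$.

\hd{6.1. Proposition.}
{\it Let $p$ be any prime, and let $E'$ be a finite extension of $E(B[p^2])$. Put
$$\Gamma:=\rho_p(\Gal(E')),\qquad \alpha:=1+v_p(m(E'))+v_p([E':\Q]).$$
Then the closed commutator subgroup of $\Gamma$ contains $U_{c\alpha}$.}

\pf Let $\Lambda\subset\h\otimes\Z_p$ be the span of $p^{-2}\log(\Gamma)$. It is Galois stable. Choose $g_1,\dots,g_r\in\Gamma$ such that the elements $X_i:=p^{-2}\log(g_i)$ span $\Lambda$. For $Y\in\Lambda$ we have $\exp(p^2Y)\in\Z_p[Y]$. So the algebra generated by the $X_i$ contains $\Gamma$, and by Lemma 4.1 it contains $p^\alpha\cD$.

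Fix $k\hookrightarrow\C_p$, and let $\gamma\in\Omega$. The composite of this embedding with $\gamma$ defines a place of $k$. The local degrees of $E'/k$ above it add up to $[E':k]$, and $k/\Q$ is Galois. So the composite extends to an embedding of $E'$ whose completion $K$ satisfies $v_p([K:\Q_p])\le v_p([E':\Q])$.

Let $\Theta_\gamma$ be the Hodge--Tate operator of $V\otimes\Q_p$ over $K$. It is the projector onto the summand $\Lie(B)\otimes\C_p(1)$, and it annihilates the Galois invariant tensor $\tau_H$. Thus it is a Hodge idempotent of type $\gamma$. By Lemma 4.2, $p^{c\alpha}\Theta_\gamma$ is integral and $p^{c\alpha}\ad(\Theta_\gamma)$ preserves $\Lambda\otimes O_{\C_p}$.

The operators $p^c\ad(X_i)$ preserve $\Lambda$ too. To see this, let $Y:=\operatorname{Ad}(g_i)-1\in\End(\h\otimes\Z_p)$. The Cayley--Hamilton theorem gives $Y^r\in p\Z_p[Y]$. As $\lfloor j/r\rfloor-v_p(j)\ge-c$ for all $j\ge1$, we get
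$$p^2\ad(X_i)=\log(1+Y)\in p^{-c}\Z_p[Y].$$

Hence all brackets of bounded length lie in $p^{-c\alpha}\Lambda\otimes O_{\C_p}$. Corollary 3.3 (b) now gives $p^{c\alpha}\g\subset\Lambda$. Since $[\g,\g]$ has finite index in $\g$, the $\Z_p$-span of the $[X_i,X_j]$ contains $p^a\g$ for some positive integer $a\le c\alpha$.

Let $s:=a+2$. The elements $\exp(p^sX_i)$ lie in $\Gamma$. Their commutators are congruent to $1+p^{2s}[X_i,X_j]$ modulo $p^{3s-1}$. Put $w:=2s+a=3s-2$. By taking products, for each $Z\in\g$ we find an element of $[\Gamma,\Gamma]$ congruent to $1+p^wZ$ modulo $p^{w+1}$. So $[\Gamma,\Gamma]\cap U_w$ surjects onto $U_w/U_{w+1}$. Taking $p$-th powers, we get the same for every $j\ge w$ in place of $w$. Thus the closure of $[\Gamma,\Gamma]$ contains $U_w$.\fin

\medskip
For $p>c$ the groups $H$ and $G$ extend to reductive group schemes over $\Z_p$. Let $\bar\Gamma_p\subset H(\F_p)$ be the image of $\Gal(E)$. We use two theorems on a subgroup $\Delta$ of $\mathbf{GL}(\bar L)$.

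\smallskip
{\bf (LP)} [LP, Thm. 0.2]. For any $p$, there are normal subgroups $\Delta_3\subset\Delta_2\subset\Delta_1$ of $\Delta$ with the following properties. The index $[\Delta:\Delta_1]$ is at most $c$. The quotient $\Delta_1/\Delta_2$ is a product of simple groups of Lie type in characteristic $p$. The quotient $\Delta_2/\Delta_3$ is abelian of order prime to $p$. The group $\Delta_3$ is a $p$-group.

\smallskip
{\bf (N)} [No, Thm. B]. Let $p>c$. Let $\Delta^+$ be the subgroup generated by the elements $x\in\Delta$ of order $p$. Let $\underline\Delta$ be the algebraic group generated by the one parameter groups $\exp(t\log x)$. Then $\Lie(\underline\Delta)$ is spanned by the $\log x$, and $\Delta^+=\underline\Delta(\F_p)^+$.

\hd{6.2. Proposition.}
{\it Let $p>cd$ be a prime that does not divide $m(E)$. There exists an extension $E_{(p)}$ of $E$ of degree at most $c$ with the following property. If $p\nmid m(E')$ for some finite extension $E'$ of $E_{(p)}$, then $\bar\Gamma_p$ contains the image of $G(\F_p)$.}

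\pf A bar denotes reduction modulo $p$. Let $Z$ be the center of $H$. As $p>c$, we may assume that $\bar\cD$ is semisimple, that $\bar\h=\bar\g\oplus\bar\z$, and that $Z^0(\F_p)$ lies in the algebra generated by $\bar\z$.

The group $\Delta:=\bar\Gamma_p$ spans $\bar\cD$, by Lemma 4.1. So $\bar L$ is semisimple and $\Delta_3=1$. An element of order $p>\operatorname{rk}(L)$ permutes the eigenspaces of $\Delta_2$ trivially. Hence $\Delta^+$ centralizes $\Delta_2$. We have $\Delta_1\subset\Delta^+\Delta_2$, because $\Delta_1/\Delta_2$ is generated by elements of $p$-power order.

Let $\Delta_2'$ be the group of $[Z:Z^0]$-th powers in $\Delta_2$. The abelian group $\Delta_2$ has at most $\operatorname{rk}(L)$ generators, so $\Delta^+\Delta_2'$ has index at most $c$ in $\Delta$. Let $E_{(p)}$ be its fixed field.

Under the hypothesis on $E'$, the group $\Delta^+\Delta_2'$ spans $\bar\cD$. So $\Delta_2$ commutes with $\bar\cD$ and lies in $Z(\F_p)$. Thus $\Delta_2'\subset Z^0(\F_p)$.

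The equations of $H^{\der}$ have bounded degree and vanish at $\exp(t\log x)$ for $t\in\F_p$. Hence $\underline\Delta\subset H^{\der}_{\F_p}$. Put $\n:=\Lie(\underline\Delta)\oplus\bar\z$. It is a Galois stable Lie subalgebra of $\bar\h$. The algebra it generates contains $\Delta^+\Delta_2'$, and so equals $\bar\cD$.

Let $X_1,\dots,X_r$ span $\n$, and let the $\Theta_\gamma$ be given by Proposition 5.2. All brackets lie in $\n\otimes F$. So $\bar\g\subset\n$, by Corollary 3.3 (a). Therefore $\underline\Delta=H^{\der}_{\F_p}$. By (N), $\Delta$ contains $H^{\der}(\F_p)^+$, which is the image of $G(\F_p)$.\fin

\medskip
Fix a sufficiently large constant $c_0$. Call $p$ {\it good} if $p>c_0$ and $\bar\Gamma_p$ contains the image of $G(\F_p)$. Call it {\it bad} otherwise.

\hd{6.3. Corollary.}
{\it Each bad prime is at most $\|B\|^c$. The product $Q$ of all bad primes is at most $2^{cd}\|B\|^c$.}

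\pf A bad prime is at most $cd$, or divides $m(E)$, or divides $m(E_{(p)})$. This gives the first assertion.

The primes of the first two kinds have product at most $2^{cd}m(E)$. Let $s$ be the number of the other bad primes, and let $P$ be their product. Let $E'$ be the composite of their fields $E_{(p)}$. By Proposition 6.2, $P$ divides $m(E')$. So $P\le c^s\|B\|^c$. As $s!\le P$, the factor $c^s$ is at most a constant times $\sqrt P$. Hence $P\le\|B\|^c$.\fin

\medskip
Let $\tilde\Gamma$ be the inverse image of $\im(\rho)$ in $G(\widehat\Z)$. The commutator map of $H$ lifts to a morphism $H\times H\to G$. The closed group $\tilde\Gamma$ contains the lifted commutators of all pairs of elements of $\im(\rho)$.

\hd{6.4. Lemma.}
{\it The group $\tilde\Gamma$ contains $\prod_{p\text{ good}}G(\Z_p)$.}

\pf Let $p$ be good. The group $G(\F_p)$ is a product of quasi-simple groups, so it is perfect. The lifted commutators therefore show that $\tilde\Gamma$ surjects onto it. For large $p$, no proper closed subgroup of $G(\Z_p)$ surjects onto $G(\F_p)$, cf. [Va2, Thm. 1.3]. So $\tilde\Gamma$ surjects onto $G(\Z_p)$, and $\tilde\Gamma\cap G(\Z_p)$ is normal in $G(\Z_p)$.

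Suppose that this normal subgroup is proper. Then its image in $G(\F_p)$ is proper. By Goursat's lemma, a simple group $\Sigma$ of Lie type in characteristic $p$ is a quotient of a closed subgroup of $\prod_{q\ne p}G(\Z_q)$. It is then a quotient of a closed subgroup of a single $G(\Z_q)$. The kernel of $G(\Z_q)\to\mathbf{GL}(L/qL)$ is prosolvable, so $\Sigma$ is a quotient of a subgroup of $\mathbf{GL}(L/qL)$.

Since $|\Sigma|\ge p>c_0$, we have $q\ge5$, and (LP) shows that $\Sigma$ is of Lie type in characteristic $q$. But simple groups of Lie type in distinct characteristics $\ge5$ are not isomorphic, cf. [Se4, Thm. 5]. Hence $G(\Z_p)\subset\tilde\Gamma$. The Lemma follows, as $\tilde\Gamma$ is closed.\fin

\hd{6.5. Proof of 1.3.1.}
By Subsection 2.3 we may work with $B$. Part (ii) follows from Corollary 6.3 and Lemma 6.4.

We prove (i). We first check that $\im(\rho_p)\cap H^{\der}(\Z_p)$ has index at most $\|B\|^c$ in $H^{\der}(\Z_p)$. For good $p$ this follows from Lemma 6.4, as the image of $G(\Z_p)$ has bounded index. For bad $p$ we apply Proposition 6.1 to $E':=E(B[p^2])$. By Lemma 4.1 and Corollary 6.3 we have
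$$p^\alpha\le p\,m(E')\,[E':\Q]\le(p\|B\|)^c\le\|B\|^c,$$
which gives the assertion.

Next we treat the abelianization. By the functoriality of canonical models, the composite $\Gal(E)\to H^{\rm ab}(\mathbb A_f)$ is given by the reciprocity law of the toric Shimura pair of $H^{\rm ab}$; see [De1, 2.2]. So there is a number field $k_1\supset k$, independent of $B$, such that on $\Gal(k_1E)$ this composite is the restriction of a fixed homomorphism $\Gal(k_1)\to H^{\rm ab}(\mathbb A_f)$.

On an open subgroup of $\widehat O_{k_1}^\times$, this homomorphism is the reflex norm $\operatorname{Res}_{k_1/\Q}\mathbb G_m\to H^{\rm ab}$, up to sign. The reflex norm is a surjection of tori, because $H$ is a Mumford--Tate group. On maximal compact subgroups at $p$ it therefore has a cokernel of order bounded independently of $p$. So the image of $\rho_p$ in $H^{\rm ab}(\Q_p)$ has index at most $cd$ in the maximal compact subgroup. Together with the bound for $H^{\der}$, this proves (i).

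We prove (iii). Let $E':=E(B[Q^2])$, so that $[E':E]\le Q^c$. For $p\mid Q$ the group $\Gamma_p:=\rho_p(\Gal(E'))$ is pro-$p$. Hence $\Gal(E')$ surjects onto $\prod_{p\mid Q}\Gamma_p$. Let $C_p\subset G(\Z_p)$ be the closed group generated by the lifted commutators of $\Gamma_p$. Using Lemma 6.4, we get
$$\tilde\Gamma\supset\prod_{p\mid Q}C_p\times\prod_{p\nmid Q}G(\Z_p).$$
The kernel of $G\to H^{\der}$ has bounded order. So Proposition 6.1 gives $[G(\Z_p):C_p]\le p^{c\alpha_p}$, where $\alpha_p$ is the number $\alpha$ defined there. Finally,
$$\prod_{p\mid Q}p^{\alpha_p}\le Q\,m(E')\,[E':\Q]\le(Q\|B\|)^c,$$
and Corollary 6.3 gives (iii).\fin

\hd{6.6. Remark.}
Proposition 3.2 is false for the $C_n$ type with $n\ge3$. The subalgebra $\mathfrak{gl}_2\times\mathfrak{so}_n$ of $\mathfrak{gsp}_{2n}$ is irreducible, and its first factor contains a Hodge idempotent. For $n$ odd, [Va1] excludes such subalgebras by Pink's theorem that the monodromy group is generated by Hodge type cocharacters. That theorem rests on generic Frobenius elements, and we have no substitute for it with polynomial bounds.

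\section*{References}
\begin{description}\itemsep0pt
\item[{[Ax]}] J. Ax, {\sl Zeros of polynomials over local fields---the Galois action}, J. Algebra {\bf 15} (1970), 417--428.
\item[{[Bo]}] F. A. Bogomolov, {\sl Sur l'alg\'ebricit\'e des repr\'esentations $l$-adiques}, C. R. Acad. Sci. Paris {\bf 290} (1980), 701--703.
\item[{[BSSW]}] T. Barthel, T. Schlank, N. Stapleton, and J. Weinstein, {\sl On the rationalization of the $K(n)$-local sphere}, arXiv:2402.00960.
\item[{[Ch]}] J. Chen, {\sl Explicit adelic index and local congruence bounds for abelian varieties of $GL_2$-type}, arXiv:2612.49784.
\item[{[Co]}] J. Commelin, {\sl The Mumford--Tate conjecture for products of abelian varieties}, Algebr. Geom. {\bf 6} (2019), 650--677.
\item[{[CM]}] A. Cadoret and B. Moonen, {\sl Integral and adelic aspects of the Mumford--Tate conjecture}, J. Inst. Math. Jussieu {\bf 19} (2020), 869--890.
\item[{[De1]}] P. Deligne, {\sl Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. {\bf 33}, Part 2 (1979), 247--289.
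\item[{[De2]}] P. Deligne, {\sl Hodge cycles on abelian varieties}, Lecture Notes in Math. {\bf 900} (1982), 9--100.
\item[{[Fa]}] G. Faltings, {\sl Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. {\bf 73} (1983), 349--366.
\item[{[GR]}] \'E. Gaudron and G. R\'emond, {\sl Polarisations et isog\'enies}, Duke Math. J. {\bf 163} (2014), 2057--2108.
\item[{[HL]}] C. Y. Hui and M. Larsen, {\sl Maximality of Galois actions for abelian and hyper-K\"ahler varieties}, Duke Math. J. {\bf 169} (2020), 1163--1207.
\item[{[Ki]}] M. Kisin, {\sl Crystalline representations and $F$-crystals}, Progr. Math. {\bf 253} (2006), 459--496.
\item[{[Lo1]}] D. Lombardo, {\sl Bounds for Serre's open image theorem for elliptic curves over number fields}, Algebra Number Theory {\bf 9} (2015), 2347--2395.
\item[{[Lo2]}] D. Lombardo, {\sl Explicit surjectivity of Galois representations for abelian surfaces and $GL_2$-varieties}, J. Algebra {\bf 460} (2016), 26--59.
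\item[{[LP]}] M. Larsen and R. Pink, {\sl Finite subgroups of algebraic groups}, J. Amer. Math. Soc. {\bf 24} (2011), 1105--1158.
\item[{[MW1]}] D. Masser and G. W\"ustholz, {\sl Galois properties of division fields of elliptic curves}, Bull. London Math. Soc. {\bf 25} (1993), 247--254.
\item[{[MW2]}] D. Masser and G. W\"ustholz, {\sl Refinements of the Tate conjecture for abelian varieties}, Abelian varieties (Egloffstein, 1993), de Gruyter, 1995, 211--223.
\item[{[No]}] M. V. Nori, {\sl On subgroups of $GL_n(\F_p)$}, Invent. Math. {\bf 88} (1987), 257--275.
\item[{[Pi]}] R. Pink, {\sl $l$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. reine angew. Math. {\bf 495} (1998), 187--237.
\item[{[Se1]}] J.-P. Serre, {\sl Groupes alg\'ebriques associ\'es aux modules de Hodge--Tate}, Ast\'erisque {\bf 65} (1979), 155--188.
\item[{[Se2]}] J.-P. Serre, {\sl Sur la semi-simplicit\'e des produits tensoriels de repr\'esentations de groupes}, Invent. Math. {\bf 116} (1994), 513--530.
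\item[{[Se3]}] J.-P. Serre, {\sl Lettre \`a Marie-France Vign\'eras du 10/2/1986}, Collected papers, Vol. IV, Springer, 2000.
\item[{[Se4]}] J.-P. Serre, {\sl Un crit\`ere d'ind\'ependance pour une famille de repr\'esentations $\ell$-adiques}, Comment. Math. Helv. {\bf 88} (2013), 541--554.
\item[{[Ta]}] J. Tate, {\sl $p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967, 158--183.
\item[{[Va1]}] A. Vasiu, {\sl Some cases of the Mumford--Tate conjecture and Shimura varieties}, Indiana Univ. Math. J. {\bf 57} (2008), 1--75.
\item[{[Va2]}] A. Vasiu, {\sl Surjectivity criteria for $p$-adic representations, Part I}, Manuscripta Math. {\bf 112} (2003), 325--355.
\item[{[Wi]}] J.-P. Wintenberger, {\sl D\'emonstration d'une conjecture de Lang dans des cas particuliers}, J. reine angew. Math. {\bf 553} (2002), 1--16.
\item[{[Za]}] Yu. G. Zarhin, {\sl Hodge groups of K3 surfaces}, J. reine angew. Math. {\bf 341} (1983), 193--220.
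\item[{[Zy]}] D. Zywina, {\sl An effective open image theorem for abelian varieties}, arXiv:1910.14171.
\end{description}
\end{document}
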